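\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{conj}{Conjecture}

\def\F{{\mathbb F}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\e{\mathbf{e}}
\def\le{\leqslant}
\def\ge{\geqslant}

\title{\bf On complete exponential sums and a uniform version of Hua's bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the complete sums
$$
S(f,q):=\sum_{x\bmod q}\e(f(x)/q),
$$
where $f$ has degree $k$ and is primitive modulo $q$, Hua~(1940) gave
a bound whose modern form is $|S(f,q)|\le C(k)q^{1-1/k}$. With the best
published values of $C(k)$ this is trivial until $\log q$ has order $k^2$,
and $C(k)$ cannot be replaced by an absolute constant. We determine the
order of the largest saving in the exponent for which an absolute constant
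is possible. It is $1/(k\log k)$. More precisely,
$$
|S(f,q)|\le q\,\bigl(c^k k!/q\bigr)^{1/(800k\log 2k)}
$$
with an absolute constant $c$, whereas $S(f,q)=q$ can occur for $q=k!$.
The main step is the bound $|S(f,p)|\le p(1-1/(400k))$ for all primes
$p\ge 3k$. From it we also deduce that Heilbronn's bound $O(\sqrt k)$ in
Waring's problem modulo $p$ holds for arbitrary polynomials of degree
$k\le p/3$. Both orders of magnitude are best possible.
\end{abstract}

\section{Introduction}

This paper concerns the complete exponential sums
$$
S(f,q):=\sum_{x\bmod q}\e(f(x)/q),\qquad
f(X)=a_kX^k+\cdots+a_0\in\Z[X],
$$
where $\e(t):=\exp(2\pi it)$ and $k\ge 2$. We call $f$ \emph{primitive
modulo $q$} if $\gcd(a_1,\ldots,a_k,q)=1$, and we put
$$
H_k(q):=\max_f|S(f,q)|,
$$
the maximum being over all such $f$ of degree at most $k$. By work going
back to Hua~\cite{Hua}, the number
$$
C(k):=\sup_{q\ge 1}\,H_k(q)/q^{1-1/k}
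$$
is finite. Chen~\cite{Chen} showed that $C(k)\le\exp(O(k))$, and
Stechkin~\cite{Ste} obtained
\begin{equation}
\label{eq:Ste}
C(k)\le\exp\bigl(k+O(k/\log k)\bigr).
\end{equation}
Cochrane~\cite{Coch} has recently refined the secondary term, in part under
the Riemann hypothesis. These estimates improve on the trivial bound
$H_k(q)\le q$ only when $\log q\ge(1+o(1))k^2$.

For monomials, Shparlinski~\cite{Shp} proved that the exponent $1-1/k$ is
admissible with a constant that does not depend on $k$. For general
polynomials this is false, because the example $f(X)=X(X+1)\cdots(X+k-1)$
gives
\begin{equation}
\label{eq:factorial}
H_k(k!)=k!.
\end{equation}
One is thus led to ask how large $\vartheta=\vartheta(k)$ can be if the
inequality
\begin{equation}
\label{eq:uniform}
H_k(q)\le A\,q^{1-\vartheta}\qquad(k\ge 2,~q\ge 1)
\end{equation}
is to hold with an absolute constant $A$. A closely related question is how
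large $q$ must be before every sum $S(f,q)$ exhibits cancellation.
Interpolation between~\eqref{eq:Ste} and the trivial bound allows
$\vartheta=1/k^2$, while~\eqref{eq:factorial} forces
$\vartheta\le(\log A)/\log k!$. We show that the second of these has the
correct order.

\begin{theorem}
\label{thm:main}
Put $\vartheta_k:=1/(800k\log 2k)$. There is an absolute constant $c$ such
that
$$
H_k(q)\le q\left(\frac{c^k\,k!}{q}\right)^{\vartheta_k}
\qquad(k\ge 2,~q\ge 1).
$$
In particular,~\eqref{eq:uniform} holds with $\vartheta=\vartheta_k$, and
$$
\sup_{q\ge 1}\,H_k(q)/q^{1-\vartheta_k}=e^{1/800}+O(1/\log k).
$$
\end{theorem}

For fixed $\eta>0$ and $q\ge(k!)^{1+\eta}$, Theorem~\ref{thm:main} gives
$H_k(q)\le(e^{-\eta/800}+o(1))q$ as $k\to\infty$. In view
of~\eqref{eq:factorial}, the threshold beyond which a constant factor is
always saved is therefore $q=(k!)^{1+o(1)}$. Moreover, $H_k(q)=o(q)$
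whenever $\log q/\log k!\to\infty$. The theorem does not determine the growth
of $C(k)$ itself; see Conjecture~\ref{conj:linear} below.

Our second result concerns Waring's problem. Heilbronn conjectured that,
unless $(p-1)/2$ divides $k$, every residue modulo a prime $p$ is a sum of
$O(\sqrt k)$ values of $X^k$. This was proved by Cipra, Cochrane and
Pinner~\cite{CCP}. For arbitrary polynomials of degree $k$ the best
published bound that we know of is linear in $k$: when no prime factor of the
modulus is less than $k$, it suffices to take $2k-1$ summands. This bound of
Cochrane, Kydoniatis, Ostergaard, Spencer and
Wilson~\cite[Corollary~4.5]{CKOSW} refines work of Mit'kin.

\begin{theorem}
\label{thm:waring}
There is an absolute constant $c_0$ with the following property. Suppose that
every prime factor of $q$ is at least $3k$, that $s\ge c_0\sqrt k$, and that
$f_1,\ldots,f_s$ have degree at most $k$ and are primitive modulo $q$. Then
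the congruence
$$
f_1(x_1)+\cdots+f_s(x_s)\equiv N\pmod q
$$
is solvable for every $N\in\Z$.
\end{theorem}

The order $\sqrt k$ cannot be lowered; see Proposition~\ref{prop:example}.

The obstacle in both problems comes from the primes $p<k^2$, for which the
Weil bound $H_k(p)\le(k-1)p^{1/2}$ (see~\cite[Theorem~5.38]{LN}) is of
essentially no use. Counting the solutions of $f(x)\equiv a\pmod p$ shows
that $H_k(p)\le p(1-1.46/k^2)$ for $p>3k$; see~\cite[Theorem~5.1]{CKOSW}.
In Corollary~\ref{cor:gap} we replace the order $1/k^2$ by $1/k$, which is
optimal.

As in the treatment of Gauss sums by Konyagin and
Shparlinski~\cite[Chapter~4]{KoSh}, the task is to show that the residues of
$f(x)$ cannot form a short vector in a certain lattice. When $p/k$ is bounded,
convolution with the Legendre symbol carries this vector into one of Craig's
lattices. The similarity between Craig lattices that underlies this step and
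the bound for their minimum are both known
(see~\cite[Chapter~8, \S6]{ConSlo} and~\cite[\S5.4]{Mar}), and we include the
short proofs. When $p/k$ is large, we compose $f$ with a random polynomial
$g$ of degree about $p/k$. The values $f(g(x))$ have limited independence, by
an observation of Joffe~\cite{Joffe}, and yet their sum always vanishes
modulo $p$. These two facts are incompatible if the residues are small. The
conflict between limited independence and a congruence condition has been
studied for random bits by Boppana, H{\aa}stad, Lee and Viola~\cite{BHLV},
and it is also akin to Venkov's use of spherical designs to bound the minima
of lattices~\cite{Ven}.

\section{Proof of Theorem~\ref{thm:main}}

\subsection{Prime moduli}
\label{sec:prime}

Throughout, $p$ is a prime and implied constants are absolute. In this
subsection $p>k$, and $f$ has degree at most $k$ and is primitive modulo $p$.
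Then $f$ is a nonconstant function on $\F_p$, so the number
$$
D:=p-|S(f,p)|
$$
is positive. Choose a real $\alpha$ with $S(f,p)=|S(f,p)|\,\e(\alpha)$, and
for $x\in\F_p$ define $b(x)\in[-\tfrac12,\tfrac12)$ by
$$
b(x)\equiv f(x)/p-\alpha\pmod 1.
$$
Then $\sum_x\e(b(x))=p-D$, where sums over $x$ or $y$ run through $\F_p$.
Since $1-\cos 2\pi u\ge 8u^2$ for $|u|\le\tfrac12$, taking real and
imaginary parts gives
\begin{equation}
\label{eq:basic}
8\sum_x b(x)^2\le D,\qquad \sum_x\sin 2\pi b(x)=0.
\end{equation}
We also use the fact that
\begin{equation}
\label{eq:vanish}
\sum_x P(x)=0\qquad(P\in\F_p[X],~\deg P\le p-2).
\end{equation}
Finally, $\chi$ denotes the Legendre symbol modulo $p$, which satisfies
\begin{equation}
\label{eq:jacobsthal}
\sum_y\chi(x-y)\chi(x'-y)=
\begin{cases}p-1&\text{if }x=x',\\ -1&\text{if }x\ne x'.\end{cases}
\end{equation}

\begin{proposition}
\label{prop:small}
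If $p\ge 2k+3$, then $D\ge 8(p-2k-1)/p$.
\end{proposition}

\begin{proof}
The number $F(x):=p(b(x)+\alpha)$ is an integer congruent to $f(x)$ modulo
$p$. Put
$$
G(y):=\sum_x b(x)\chi(x-y)=\frac1p\sum_xF(x)\chi(x-y).
$$
The polynomial $f(X)(X-y)^{(p-1)/2}$ has degree at most $p-2$, so
$G(y)\in\Z$ by~\eqref{eq:vanish}. Clearly $\sum_yG(y)=0$.
By~\eqref{eq:jacobsthal} and~\eqref{eq:basic},
\begin{equation}
\label{eq:normG}
\sum_yG(y)^2=p\sum_xb(x)^2-\Bigl(\sum_xb(x)\Bigr)^2\le pD/8.
\end{equation}
Using~\eqref{eq:jacobsthal} again, we find that
$$
\sum_yG(y)\chi(x-y)=F(x)-a\qquad(x\in\F_p)
$$
for a constant $a$, which must be an integer. Hence
$$
\sum_yG(y)(X-y)^{(p-1)/2}=f(X)-a
$$
in $\F_p[X]$, as both sides have degree less than $p$ and agree on $\F_p$.
In particular, $G$ is not identically zero. Put $n:=(p-1)/2-k$. Comparing
the coefficients of the powers of $X$ above $X^k$, we obtain
\begin{equation}
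\label{eq:powersums}
\sum_yG(y)y^j\equiv 0\pmod p\qquad(0\le j<n).
\end{equation}

The positive and negative parts of $G$ define two disjoint multisets in
$\F_p$ of the same size $t\ge 1$. If $t<n$, their first $t$ power sums agree
by~\eqref{eq:powersums}. Since $t<p$, Newton's identities would then make the
multisets equal. Therefore $t\ge n$, and
$$
\sum_yG(y)^2\ge\sum_y|G(y)|=2t\ge p-2k-1.
$$
The result now follows from~\eqref{eq:normG}.
\end{proof}

To treat larger primes we need an exponential moment of $b$.

\begin{lemma}
\label{lem:moment}
For either choice of sign,
$$
\frac1p\sum_x\exp(\pm4\pi b(x))\le 1+\frac{268D}{p}.
$$
\end{lemma}

\begin{proof}
For $|t|\le\pi$ the power series of the exponential function gives
$$
e^{2t}\le 1+2t+(e^{2\pi}-1-2\pi)t^2/\pi^2.
$$
In the same range $t\le\sin t+t^2/\pi$. This is clear for $t\le 0$; for
$0\le t\le\pi/2$ it follows from $\sin t\ge t-t^3/6$; and the symmetry
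$t\mapsto\pi-t$ covers the remaining values. Thus
$$
e^{2t}\le 1+2\sin t+(e^{2\pi}-1)t^2/\pi^2.
$$
Take $t:=\pm2\pi b(x)$, sum over $x$, and apply~\eqref{eq:basic} together
with the inequality $(e^{2\pi}-1)/2<268$.
\end{proof}

\begin{proposition}
\label{prop:large}
If $p\ge 12k$, then $D\ge(p/k-12)/387$.
\end{proposition}

\begin{proof}
Let $r$ be the largest even integer not exceeding $p/k$. Choose $g$ uniformly
at random among the polynomials in $\F_p[X]$ of degree less than $r$, and let
$u_x$ $(x\in\F_p)$ be independent and uniformly distributed in $\F_p$. Put
$$
U:=\sum_xb(g(x)),\qquad W:=\sum_xb(u_x).
$$
By Lagrange interpolation, the values of $g$ at any $r$ distinct points are
independent and uniformly distributed. Expanding the powers, we see that
\begin{equation}
\label{eq:moments}
\E\,U^j=\E\,W^j\qquad(0\le j\le r).
\end{equation}

The degree of $f\circ g$ is at most $(r-1)k\le p-2$. Hence~\eqref{eq:vanish}
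shows that $U\equiv-p\alpha\pmod 1$ for every $g$, and so $|\E\,\e(U)|=1$.
By independence,
$$
|\E\,\e(W)|=(1-D/p)^p\le e^{-D}.
$$
As $r$ is even, for real $t$ we have
$$
\biggl|\e(t)-\sum_{j<r}\frac{(2\pi it)^j}{j!}\biggr|
\le\frac{(2\pi t)^r}{r!}\le 2^{-r}(\cosh 4\pi t-1).
$$
We apply the first inequality to $U$ and to $W$ and use~\eqref{eq:moments}.
With the second inequality and Lemma~\ref{lem:moment}, this yields
$$
1-e^{-D}\le\bigl|\E\,\e(U)-\E\,\e(W)\bigr|
\le 2\,\E\frac{(2\pi W)^r}{r!}
\le 2^{1-r}\bigl(e^{268D}-1\bigr).
$$
Now $e^{268D}-1\le 268\,e^{268D}(1-e^{-D})$. Since $D>0$, we may cancel the
factor $1-e^{-D}$, and we find that
$$
e^{268D}\ge 2^{r-1}/268\ge 2^{r-10}.
$$
It remains to note that $r>p/k-2$ and $268/\log 2<387$.
\end{proof}

\begin{corollary}
\label{cor:gap}
For $k\ge 2$ and every prime $p\ge 3k$ we have
$$
H_k(p)\le p\left(1-\frac1{400k}\right).
$$
\end{corollary}

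\begin{proof}
We must show that $D\ge p/(400k)$. For $p\ge 400k$ this follows from
Proposition~\ref{prop:large}. For $3k\le p<400k$ we have $p\ge 2k+3$ (when
$k=2$, because $p$ is prime) and $(2k+1)/p\le 5/6$, so
Proposition~\ref{prop:small} gives $D\ge 4/3$.
\end{proof}

\subsection{Composite moduli}
\label{sec:composite}

The Chinese remainder theorem shows that $H_k(q)$ is a multiplicative
function of $q$. For large prime powers we use the theorem of Cochrane and
Zheng~\cite{CochZh}, which states that
\begin{equation}
\label{eq:CZ}
H_k(p^m)\le 4.41\,p^{m(1-1/k)}
\end{equation}
for every prime $p$ and every $m\ge 1$. The next result is responsible for
the factor $k!$ in Theorem~\ref{thm:main}. As in the work of Loxton and
Vaughan~\cite{LoxVau}, the proof is based on the $p$-adic zeros of $f'$.

\begin{proposition}
\label{prop:powers}
For every prime $p$ and every $m\ge 1$ we have $H_k(p^m)\le p^m\mu_p/m$,
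where
$$
\mu_p:=\frac{k}{p-1}+\frac{2\log k}{\log p}+4.
$$
\end{proposition}

\begin{proof}
Let $f$ have degree at most $k$ and be primitive modulo $p$, and let $v$ be
the valuation on $\overline{\Q}_p$ with $v(p)=1$. With respect to the Haar
probability measure,
\begin{equation}
\label{eq:integral}
p^{-m}S(f,p^m)=\int_{\Z_p}\e(f(x)/p^m)\,dx.
\end{equation}
Factor the derivative as
$$
f'(X)=a\prod_i(X-\zeta_i)\prod_h(1-\xi_hX),\qquad
v(\zeta_i)\ge 0,\quad v(\xi_h)>0.
$$
There are fewer than $k$ linear factors. By Gauss's lemma, $v(a)$ is the
least valuation of a coefficient of $f'$, and so $v(a)\le\log k/\log p$. For
$x\in\Z_p$ different from all the $\zeta_i$, put
$$
n_i(x):=\lceil v(x-\zeta_i)\rceil,\qquad
j(x):=2+\max_in_i(x),\qquad
w(x):=v(f'(x)),
$$
an empty maximum being zero. Note that $w(x)=v(a)+\sum_iv(x-\zeta_i)$.

For $l\ge 1$, the points with $n_i(x)\ge l$ lie in a single residue class
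modulo $p^l$. Consequently
$$
\int n_i\,dx\le\frac1{p-1},\qquad
\int\max_in_i\,dx\le\sum_{l\ge 1}\min\{1,kp^{-l}\}
\le\frac{\log k}{\log p}+2,
$$
and therefore
\begin{equation}
\label{eq:mean}
\int_{\Z_p}\bigl(j(x)+w(x)\bigr)\,dx\le\mu_p.
\end{equation}

Each of the functions $y\mapsto v(y-\zeta_i)$ is constant on the disc
$x+p^{j(x)}\Z_p$, hence so are $j$ and $w$. These discs therefore partition
$\Z_p$, apart from finitely many points. Fix one of them and write $j:=j(x)$.
The polynomial $f'(x+p^jY)/f'(x)$ is a product of factors $1+\eta Y$ with
$v(\eta)\ge 2$, so its coefficient of $Y^l$ has valuation at least $2l$.
Since $v(l+1)\le l$, integration gives
$$
f(x+p^jY)=f(x)+p^jf'(x)\bigl(Y+pQ(Y)\bigr),\qquad Q\in\Z_p[Y].
$$
The map $y\mapsto y+pQ(y)$ is an isometry of $\Z_p$ and so preserves the
measure. It follows that the disc contributes nothing to~\eqref{eq:integral}
if $j(x)+w(x)<m$. By~\eqref{eq:mean}, the remaining discs have total measure
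at most $\mu_p/m$.
\end{proof}

We can now finish the proof. Write $\vartheta:=\vartheta_k$, so that
$k\vartheta<1/1000$, and put $R(q):=H_k(q)/q^{1-\vartheta}$. We claim that
\begin{equation}
\label{eq:local}
R(p^m)\le\begin{cases}1&\text{if }p\ge 3k,\\
p^{\vartheta\mu_p}&\text{if }p<3k.\end{cases}
\end{equation}
If $p^m\ge e^{2k}$, then~\eqref{eq:CZ} gives
$R(p^m)\le 4.41\,e^{-2(1-k\vartheta)}<1$. We may therefore assume that
$p^m<e^{2k}$, in which case $p^{m\vartheta}<2$.

Suppose that $p\ge 3k$. If $m\ge 2$, the substitution $x\mapsto x+p^{m-1}y$
shows that only those $x$ with $p\mid f'(x)$ contribute to $S(f,p^m)$, and
thus $H_k(p^m)\le kp^{m-1}\le p^m/3$. If $m=1$ and $p>4k^2$, the Weil bound
gives $H_k(p)\le p/2$. In both cases $R(p^m)<1$. If $m=1$ and $p\le 4k^2$,
then $p^\vartheta\le\exp(1/(400k))$, and $R(p)\le 1$ by
Corollary~\ref{cor:gap}.

Suppose next that $p<3k$. For $m\le\mu_p$ the claim is trivial. For
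$m>\mu_p$ we note that $p^{\vartheta t}/t$ is decreasing for $0<t\le m$,
because $m\vartheta\log p<1$. Proposition~\ref{prop:powers} then gives
$$
R(p^m)\le\mu_p\,p^{\vartheta m}/m\le p^{\vartheta\mu_p},
$$
and~\eqref{eq:local} is established.

By the estimates of Mertens and Chebyshev,
$$
\sum_{p<3k}\mu_p\log p=k\sum_{p<3k}\frac{\log p}{p-1}+O(k)=\log k!+O(k).
$$
As $R$ is multiplicative,~\eqref{eq:local} implies that
$R(q)\le(c^kk!)^\vartheta$ for all $q$. On the other hand,
$R(k!)=(k!)^\vartheta$ by~\eqref{eq:factorial}. Both quantities are
$e^{1/800}+O(1/\log k)$, and Theorem~\ref{thm:main} follows.

\section{Further results and conjectures}
\label{sec:further}

We first deduce Theorem~\ref{thm:waring} from Corollary~\ref{cor:gap}. A
direct application of the circle method would require about $k\log p$
summands, so we study the growth of sumsets instead. To avoid the loss of a
logarithm we use the principle that small doubling at one scale persists at
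all larger scales. Breuillard and Tointon~\cite{BT} established this for
arbitrary groups and applied it to spectral gaps. Only the elementary abelian
case is needed here.

\begin{lemma}
\label{lem:growth}
Let $p\ge 3k$, and let $f$ have degree at most $k$ and be primitive modulo
$p$. Put $V:=f(\F_p)$, and let $B_j$ be the $j$-fold sumset of $V-V$. There
is a number $L=O(\sqrt k)$, depending only on $k$, such that
$$
|B_j|\ge p\min\{1,(j/L)^{16}\}\qquad(j\ge 1).
$$
\end{lemma}

\begin{proof}
The sets $B_j$ are symmetric and increase with $j$, and $|B_1|\ge|V|\ge p/k$.
We begin by showing that
\begin{equation}
\label{eq:spectral}
|B_{2J}|\le p/2\quad\Longrightarrow\quad
|B_{2J}|\ge\frac{J^2}{400k}\,|B_J|.
\end{equation}
Let $\ell(y)$ be the least $j\ge 0$ with $y\in B_j$, where $B_0:=\{0\}$, and
put $\phi:=\max\{0,2J-\ell\}$. For $z\in B_1$ the difference
$\phi(y+z)-\phi(y)$ is at most $1$ in absolute value and vanishes for
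$y\notin B_{2J}$. We average the sum of its squares over $z=f(x)-f(x')$.
With $\widehat\phi(a):=\sum_y\phi(y)\e(ay/p)$, Parseval's identity and
Corollary~\ref{cor:gap} give
\begin{align*}
|B_{2J}|&\ge\frac2p\sum_{a\ne 0}|\widehat\phi(a)|^2
\left(1-\frac{|S(af,p)|^2}{p^2}\right)\\
&\ge\frac1{200k}\biggl(\sum_y\phi(y)^2
-\frac1p\Bigl(\sum_y\phi(y)\Bigr)^2\biggr).
\end{align*}
If $|B_{2J}|\le p/2$, then by Cauchy's inequality the last bracket is at
least $\frac12\sum_y\phi(y)^2\ge\frac12J^2|B_J|$. This
proves~\eqref{eq:spectral}.

Now let $i\ge 1$ be the least power of $4$ for which $|B_{4i}|\le 16|B_i|$.
For every power $i'\le i$ of $4$ we have
\begin{equation}
\label{eq:early}
|B_{i'}|\ge(i')^2p/k,
\end{equation}
and in particular $i\le\sqrt k$. We claim that
\begin{equation}
\label{eq:persist}
|B_J|\le(200J/j)^{16}|B_j|\qquad(J\ge j\ge 48i).
\end{equation}
Following Ruzsa's covering argument, choose a maximal set $T\subseteq B_{3i}$
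for which the translates $t+B_i$ $(t\in T)$ are disjoint. Then $|T|\le 16$
and $B_{3i}\subseteq T+B_{2i}$. Put $n:=\lceil J/i\rceil$ and
$u:=\lfloor j/(48i)\rfloor$. By induction, each element of $B_{ni}$ has the
form $y+\sum_{t\in T}n_tt$ with $y\in B_{2i}$ and $0\le n_t\le n$. Write
$n_t=uq_t+r_t$ with $0\le r_t<u$. Then $y+\sum_tr_tt\in B_j$, and each $q_t$
takes at most $n/u+1\le 200J/j$ values. This proves~\eqref{eq:persist}.

Put $J_0:=\lceil 400^9\sqrt k\,\rceil$ and $L:=800J_0$.
By~\eqref{eq:persist} we have $|B_{2J_0}|\le 400^{16}|B_{J_0}|$.
Hence~\eqref{eq:spectral} forces $|B_{2J_0}|>p/2$, and so $B_j=\F_p$ for
$j\ge 4J_0$. For $48i\le j\le 4J_0$ the lemma follows from~\eqref{eq:persist}
with $J:=4J_0$. For $j<48i$, let $i'$ be the largest power of $4$ not
exceeding $\min\{i,j\}$. Then $i'\ge j/48$, and~\eqref{eq:early} gives
$|B_j|\ge pj^2/(48^2k)\ge p(j/L)^{16}$.
\end{proof}

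\begin{proof}[Proof of Theorem~\ref{thm:waring}]
First let $q=p$ be prime. We pass from growth to expansion by the argument of
Coulhon and Saloff-Coste~\cite{CSC}. Let $V$ be the value set of any one of
the $f_i$, and let $M\subseteq\F_p$ satisfy $0<|M|\le 2^{-n}p$ with $n\ge 1$.
Put $j_n:=\lceil 2^{-(n-1)/16}L\rceil$. Lemma~\ref{lem:growth} gives
$|B_{j_n}|\ge 2|M|$. Since
$$
\sum_{z\in\F_p}|M\cap(M+z)|=|M|^2,
$$
some $z\in B_{j_n}$ satisfies $|(M+z)\setminus M|\ge|M|/2$. The left side of
this inequality is a subadditive function of $z$, so it is at least
$|M|/(2j_n)$ for some $z\in V-V$. Therefore
$$
|M+V|\ge\left(1+\frac1{2j_n}\right)|M|.
$$

Now add the value sets of the $f_i$ one after another. The size of the sumset
starts at $p/k$ or more, and it stays in each interval $(2^{-n-1}p,2^{-n}p]$
for at most $2j_n$ steps. It thus exceeds $p/2$ after at most
$$
1+\sum_{1\le n\le\log_2k}2j_n=O(\sqrt k)
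$$
summands. Two subsets of $\F_p$ of size greater than $p/2$ have sumset
$\F_p$, which settles the case of a prime modulus.

For $q=p^m$ we use Mit'kin's lifting argument (see~\cite[Lemma~4.2]{CKOSW}).
Choose $x_1$ with $p\nmid f_1'(x_1)$, solve the congruence modulo $p$ in the
other variables, and adjust $x_1$ by Hensel's lemma. The general case follows
from the Chinese remainder theorem.
\end{proof}

The polynomial $X^{(p-1)/2}$ shows that in Corollary~\ref{cor:gap} and
Theorem~\ref{thm:waring} the bound $3k$ cannot be replaced by $2k$. The next
result shows that the orders $1/k$ and $\sqrt k$ are sharp for every large
prime in the range $3k\le p\le 6k$.

\begin{proposition}
\label{prop:example}
For every prime $p\ge 17$ there is a nonconstant $f\in\F_p[X]$ of degree at
most $(p-1)/6$ such that $|S(f,p)|\ge p-8\pi^2$, and such that at least
$(p-1)/(4\sqrt p)$ values of $f$ are needed to represent every residue.
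\end{proposition}

\begin{proof}
Put $F(t):=\sum_x\chi(x^3-x+t)$. Hasse's bound, and a direct calculation when
the cubic has a repeated root, give $|F(t)|\le 2\sqrt p$. Modulo $p$, the
integer $F(t)$ is the value at $t$ of the polynomial
$$
f(X):=\sum_j\binom{(p-1)/2}{j}X^{(p-1)/2-j}\sum_x(x^3-x)^j.
$$
By~\eqref{eq:vanish} only $j\ge(p-1)/3$ contribute, so $\deg f\le(p-1)/6$.
We have $\sum_tF(t)=0$. As $x^3-x$ does not permute $\F_p$, the
identity~\eqref{eq:jacobsthal} shows that $\sum_tF(t)^2>0$. Thus $F$ is not
constant, and since $4\sqrt p<p$, neither is $f$. Finally,
$\cos(2\pi F(t)/p)\ge 1-8\pi^2/p$ for every $t$, and a sum of $s$ values of
$F$ is one of at most $4s\sqrt p+1$ integers.
\end{proof}

Taking $q:=k!\prod_{k<p\le 6k}p$, we see from~\eqref{eq:factorial} and
Proposition~\ref{prop:example} that $H_k(q)=(1+o(1))q$. Consequently
$$
C(k)\ge(e^4+o(1))\,k\qquad(k\to\infty).
$$
We know of no construction that does better by more than a constant factor,
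which suggests the following.

\begin{conj}
\label{conj:linear}
We have $C(k)=O(k)$.
\end{conj}

This would require the saving $1/k$ in Corollary~\ref{cor:gap} to be raised
to about $(\log p)/k$ for most primes with $p/k$ large, and our method does
not reach that far. We also expect that the ratio $6$ in
Proposition~\ref{prop:example} marks a real change of behaviour.

\begin{conj}
For each fixed $\eta>0$ we have $p-H_k(p)\to\infty$ as $p\to\infty$,
uniformly for $2\le k\le p/(6+\eta)$.
\end{conj}

\end{document}
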